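\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}{Open Question}

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ret}{\operatorname{ret}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Nhbd}{\mathcal{N}}

\title{Characterizations of Stability in $\Out(F_n)$ via Cyclic Splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
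We characterize the stable subgroups of $\Out(F_n)$ for $n\geq 3$. A finitely generated subgroup is stable exactly when its orbit map to the graph of maximally cyclic splittings is a quasi-isometric embedding, or equivalently when it is strongly quasiconvex of infinite index. The main step is to show that every Morse subset of $\Out(F_n)$ is either coarsely dense or quasi-isometrically embedded in that graph. As an application, we prove that $\Out(F_n)$ is Morse local-to-global and has $\sigma$-compact Morse boundary.
\end{abstract}

\maketitle

\section{Introduction}

Farb and Mosher \cite{FM02} carried the notion of a convex cocompact Kleinian group over to mapping class groups. Their subgroups have since been described in several quite different ways, some of which are collected in the following theorem.

\begin{thm}[\cite{KL08,Ham05,DT15,Kim19,Gar}]\label{mcg}
Let $\Sigma$ be a closed orientable surface of genus at least two. An infinite, finitely generated subgroup $H<\operatorname{Mod}(\Sigma)$ is convex cocompact if and only if one of the following equivalent conditions holds:
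\begin{enumerate}
\item $H$ is stable.
\item $H$ is strongly quasiconvex and has infinite index.
\item An orbit map of $H$ to the curve graph is a quasi-isometric embedding.
\item The limit set of $H$ in the Morse boundary is nonempty and compact, and consists of conical limit points.
\end{enumerate}
\end{thm}

Conditions (1), (2) and (4) make sense in any finitely generated group. Garcia \cite{Gar}, building on Cordes and Durham \cite{CD19}, showed that (1) and (4) are always equivalent. Condition (3) is the one that can be checked in practice, but it depends on finding a hyperbolic graph which sees every Morse direction of the group.

For $\Out(F_n)$, one half of the picture is understood. Algom-Kfir \cite{Alg11} showed that fully irreducible elements are Morse. Hamenst\"adt and Hensel \cite{HH18} and Dowdall and Taylor \cite{DoT18} studied the subgroups which quasi-isometrically embed in the free factor graph, now called convex cocompact, in terms of the Lipschitz metric on Outer space. Aougab, Durham and Taylor \cite{ADT17} proved that these subgroups are stable. Garcia deduced that their limit sets are conical and remarked that the converse is unlikely, referring to a classification of stable subgroups announced by Hamenst\"adt. We know of no written account of that classification, and we do not use it.

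The purpose of this paper is to extend the four conditions of Theorem \ref{mcg} to $\Out(F_n)$. The role of the curve graph is played by the graph $\Z$ of one-edge splittings of $F_n$ over trivial or maximal cyclic subgroups.

\begin{thm}\label{main}
Let $n\geq3$, and let $H<\Out(F_n)$ be infinite and finitely generated. The following are equivalent:
\begin{enumerate}
\item $H$ is stable.
\item $H$ is strongly quasiconvex and has infinite index.
\item An orbit map $H\to\Z$ is a quasi-isometric embedding.
\item The limit set of $H$ in the Morse boundary is nonempty and compact, and consists of conical limit points.
\end{enumerate}
\end{thm}

We deduce this from a statement which does not involve subgroups.

\begin{thm}\label{detect}
Let $n\geq3$, give $\Out(F_n)$ a word metric $d$, and let $\psi:\Out(F_n)\to\Z$ be an orbit map.
\begin{enumerate}
\item For every Morse gauge $N$ there is $D$ such that every $N$-Morse subset $Y\subseteq\Out(F_n)$ is either $D$-dense or satisfies $d_\Z(\psi(x),\psi(y))\geq d(x,y)/D-D$ for all $x,y\in Y$.
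\item A $(\lambda,c)$-quasi-geodesic $\gamma$ in $\Out(F_n)$ is Morse if and only if $\psi\circ\gamma$ is a quasi-geodesic. Given $(\lambda,c)$, the Morse gauge of $\gamma$ and the quasi-geodesic constants of $\psi\circ\gamma$ are each bounded in terms of the other.
\end{enumerate}
\end{thm}

\begin{remark}
The main content of the paper is Theorem \ref{detect}(1), which is proved in Sections \ref{sec:proj} and \ref{sec:progress}. It gives $(2)\Rightarrow(3)$ in Theorem \ref{main}. The implication $(3)\Rightarrow(1)$ is easier and is proved in Section \ref{sec:return}, following a pattern familiar from \cite{BF14,Sis16}. The implication $(1)\Rightarrow(2)$ follows from \cite{Tra19}, and $(1)\Leftrightarrow(4)$ is Garcia's theorem.
\end{remark}

Let us compare these results with the literature. The analog of Theorem \ref{detect}(2) for hierarchically hyperbolic groups is due to Abbott, Behrstock and Durham \cite{ABD21}; see also \cite{CCT26} for Coxeter groups, and \cite{FHMM26} for a general criterion for the equivalence of (1) and (2) in Theorem \ref{mcg}. In the hierarchical setting one shows that Morse geodesics make progress by comparing them with hierarchy paths, which are quasi-geodesics both in the group and, after reparametrization, in the hyperbolic graph. Folding paths are not a substitute in $\Out(F_n)$, since they can be exponentially longer than the distance between their endpoints. Nor is there a soft argument: Abbott and Zbinden \cite{AZ26} constructed a non-elementary Morse local-to-global group with a Morse element which is not acylindrically hyperbolic.

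Our proof has two main ingredients. The first attaches a \emph{return group} to each edge along a folding path, and shows that the path makes progress in $\Z$ only when these groups are not elliptic in any splitting. This is in the spirit of the Two Over All theorem of Handel and Mosher \cite{HM22}. The second transports a graph on a folding path along a Morse geodesic, one Nielsen move at a time, as in the asynchronous combing of Hatcher and Vogtmann \cite{HV96}. Long edges survive the transport, and this pins down where the graph projects to the geodesic, however long the folding path may be.

One characterization for mapping class groups, due to Bestvina, Bromberg, Kent and Leininger \cite{BBKL20}, has no counterpart in Theorem \ref{main}.

\begin{question}
Is an undistorted subgroup of $\Out(F_n)$ stable if all of its infinite order elements are Morse?
\end{question}

\subsection{Applications}

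Russell, Spriano and Tran \cite{RST22} call a space \emph{Morse local-to-global} if, for every gauge $N$ and all $\lambda,c$, there is a scale $L$ such that the paths which are $N$-Morse $(\lambda,c)$-quasi-geodesics on every interval of length $L$ are uniformly Morse quasi-geodesics. They established this property for mapping class groups and CAT(0) groups, among others, and the case of $\Out(F_n)$ was left open. Theorem \ref{detect}(2) says that $\Out(F_n)$ is \emph{Morse detectable} in their sense.

\begin{thm}\label{mltg}
For $n\geq 3$, the group $\Out(F_n)$ is Morse local-to-global, and its Morse boundary is $\sigma$-compact.
\end{thm}

The general theory of such groups therefore applies to $\Out(F_n)$. This includes the combination theorems for stable subgroups of \cite{RST22}, and the rationality of the growth series of stable subgroups \cite{CRSZ22}.

Combining Theorem \ref{detect} with work of Gupta and Wigglesworth \cite{GW} identifies the Morse elements. It also confirms Garcia's expectation.

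\begin{cor}\label{elements}
Let $n\geq3$. An element of $\Out(F_n)$ is Morse if and only if it has an attracting lamination which is not carried by a vertex group of any one-edge splitting over a trivial or maximal cyclic subgroup. In particular, some subgroups with nonempty, compact, conical limit set are not convex cocompact.
\end{cor}

\section{Background}

We fix $n\geq3$ and write $F=F_n$. All constants may depend on $n$. A path $\sigma$ in a graph has length $|\sigma|$ and endpoints $\sigma_-,\sigma_+$. The closed $r$-neighborhood of $Y$ is $\Nhbd_r(Y)$.

\subsection{Morse subsets}

A set $Y$ of vertices in a connected, locally finite graph is \emph{$N$-Morse} if every $(\lambda,c)$-quasi-geodesic with endpoints in $Y$ lies in $\Nhbd_{N(\lambda,c)}(Y)$. A subgroup is \emph{strongly quasiconvex} if it is a Morse subset. It is \emph{stable} if it is finitely generated and undistorted, and its geodesics are uniformly Morse in the ambient group. Strongly quasiconvex subgroups are finitely generated and undistorted, and the stable subgroups are the hyperbolic ones among them \cite{Tra19}.

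We write $\pi$ for a choice of closest point projection to $Y$.

\begin{lemma}\label{contract}
For every $N$ and $\epsilon>0$ there is $r$ with the following property. If $Y$ is $N$-Morse and every vertex of a path $\sigma$ is at distance at least $r$ from $Y$, then
\[d(\pi(\sigma_-),\pi(\sigma_+))\leq\epsilon\big(|\sigma|+d(\sigma_+,Y)\big).\]
\end{lemma}

\begin{proof}
By \cite[Theorem 1.4]{ACGH17} there is a sublinear function $\rho$, depending only on $N$, such that $d(x,y)\leq d(x,Y)$ implies $d(\pi(x),\pi(y))\leq\rho(d(x,Y))$. Choose $r\geq1$ so that $\rho(s)\leq\epsilon s$ for $s\geq r$. Cut $\sigma$ into steps, where the step starting at $x$ has length $d(x,Y)$, except that the last may be shorter. Each step moves $\pi$ by at most $\epsilon\, d(x,Y)$. For the last step, $d(x,Y)$ is at most its length plus $d(\sigma_+,Y)$.
\end{proof}

To prove that a quasi-geodesic is Morse we use middle recurrence.

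\begin{lemma}[\cite{DMS10,ADT17}]\label{middle}
Let $\gamma$ be a $(\lambda,c)$-quasi-geodesic. Suppose that for every $A$ there is $r(A)$ such that, for all $a<b$, every path from $\gamma(a)$ to $\gamma(b)$ of length at most $A(b-a)$ passes within $r(A)$ of the image of the middle third of $[a,b]$. Then $\gamma$ is Morse, with gauge depending only on $\lambda$, $c$ and $r(\cdot)$. \hfill$\square$
\end{lemma}

\subsection{Splittings and the spine}

In this paper a \emph{splitting} is a nontrivial minimal action of $F$ without inversions on a simplicial tree, with trivial or maximal cyclic edge stabilizers. It is \emph{free} if all edge stabilizers are trivial. A \emph{sphere} is a one-edge free splitting. Two splittings are \emph{compatible} if they are collapses of a common splitting. The vertices of $\Z$ are the one-edge splittings, and two of them are adjacent if they are compatible. The graph $\Z$ is hyperbolic. This is due to Horbez \cite{Hor16}, following Handel and Mosher \cite{HM13a} and Mann \cite{Man14}.

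A \emph{marking} $x$ is a splitting $T_x$ on which $F$ acts freely. We identify it with the marked graph $T_x/F$, and call it a \emph{rose} if this graph has one vertex. Its \emph{natural} vertices are those of valence at least three, and its \emph{natural edges} are the arcs between them. Each of the at most $3n-3$ natural edges of $x$ determines a sphere, and we call these the spheres of $x$.

Let $(\K,d)$ be the $1$-skeleton of the spine of Outer space \cite{CV86}. Its vertices are the markings, and two are adjacent if one collapses onto the other. As $\Out(F_n)$ acts properly and cocompactly on $\K$, it suffices to prove Theorem \ref{detect} for $\K$. From now on $\psi(x)$ denotes a chosen sphere of $x$, and $d_\Z(x,y)=d_\Z(\psi(x),\psi(y))$. Note that $d_\Z\leq d$. For a free splitting $V$, let $\K_V$ be the subgraph spanned by the markings which collapse onto $V$.

\begin{defn}
A subgroup of $F$ is \emph{rigid} if it does not fix a vertex in any splitting. A set $\A$ of conjugacy classes \emph{fills} if there is no sphere in which all of its elements are elliptic.
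\end{defn}

Recall that an $\mathbb R$-tree action of $F$ is \emph{very small} if it is nontrivial and minimal, with trivial or maximal cyclic arc stabilizers and trivial tripod stabilizers. Markings and one-edge splittings are very small. We use three facts. The space of very small trees is projectively compact \cite{CL95}. Point stabilizers in very small trees are finitely generated \cite{GaL95}. A finitely generated subgroup which fixes a point in a very small tree is not rigid \cite[Section 9.4]{GL15}.

\begin{lemma}\label{rigid}
\begin{enumerate}
\item An increasing union of finitely generated non-rigid subgroups is not rigid.
\item Let $X$ be a finite set generating a rigid subgroup, and let $B\geq0$. There are only finitely many markings $x$ such that some point of $T_x$ is moved at most $B$ by each element of $X$, where natural edges have length one.
\end{enumerate}
\end{lemma}

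\begin{proof}
(1) If all the subgroups are cyclic, the chain stabilizes. Otherwise, take a projective limit of one-edge splittings in which the successive subgroups are elliptic. Each subgroup fixes a point of the limit, and this point is unique once the subgroup is not cyclic. So the union lies in a point stabilizer, which is not rigid.

(2) An infinite sequence of such markings would subconverge, after scaling by factors tending to zero, to a very small tree in which $\langle X\rangle$ fixes a point.
\end{proof}

An edge of a sphere divides $\partial F$ into two clopen sets. The next lemma is the core of Stallings' proof of Whitehead's lemma \cite{Sta99}.

\begin{lemma}\label{tip}
Let $\partial F=P^+\sqcup P^-$ be a partition into nonempty clopen sets, and let $z$ be a possibly subdivided marking. There is a vertex $v$ of $T_z$ whose directions are partitioned as $D^+\sqcup D^-\sqcup D^0$, where $D^\pm\neq\emptyset$, $|D^0|\leq1$, and all ends in the directions of $D^\pm$ lie in $P^\pm$.
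\end{lemma}

\begin{proof}
Take a minimal finite subtree such that each complementary component has all its ends in $P^+$ or all its ends in $P^-$. Let $v$ be a leaf of this subtree, or its only vertex, and let $D^0$ consist of the direction into the subtree if there is one. By minimality both $D^+$ and $D^-$ are nonempty.
\end{proof}

\subsection{Folding paths}

A \emph{graph over} a marking $x$ is a marking $z$, subdivided into edges called \emph{letters}, with a map $z\to x$ that respects the markings and sends each letter onto a natural edge. We use the same terms for the lift $T_z\to T_x$. If $x$ is a rose, this amounts to labelling the letters by elements of a basis. A path, line or circle in $z$ is \emph{legal} if its image in $x$ is immersed.

We say that $z$ \emph{carries} a set $\A$ of conjugacy classes if the immersed circles representing $\A$ in $z$ are legal. It is \emph{covered} by $\A$ if these circles cross every letter. It is \emph{recurrent} if every letter lies on a legal circle. A filling set covers every marking, so a graph which carries a filling set is recurrent. In a recurrent graph every legal path extends to a legal line.

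A \emph{fold} identifies two letters with the same initial vertex and the same image. Folding a recurrent graph gives a recurrent graph with one letter fewer, which still carries whatever the first one carried. The two markings have a common refinement, obtained by folding halfway. So they are at distance at most $2$ in $\K$ and at most $1$ in $\Z$. Folds can be performed until $x$ is reached.

\begin{lemma}\label{recurrent}
Let $z$ be a recurrent graph over $x$.
\begin{enumerate}
\item The number of letters of $z$ is at least $d(z,x)/2$, and is bounded above in terms of $d(z,x)$.
\item The legal lines through a given letter of $T_z$ have at most $12n$ natural edges in common.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The lower bound follows by folding. By cutting a legal circle at a repeated edge, we see that each letter lies on a legal circle which crosses each oriented natural edge at most once. The number of letters on this circle is the length in $x$ of its conjugacy class, which is bounded in terms of $d(z,x)$.

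(2) Otherwise $z$ contains a cycle $c$ of distinct oriented natural edges, each of which has the next one as its only legal continuation. Let $E,E'$ be consecutive on $c$, meeting at $v$. All directions at $v$ other than $E'$ have the same image in $x$. So every edge arriving at $v$, except the reverse of $E'$, has $E'$ as its only legal continuation. There are at least two such edges, and only $E$ is on $c$. A legal path through another one enters $c$ and never leaves, which contradicts recurrence.
\end{proof}

\begin{lemma}\label{foldpath}
Let $u$ and $m$ be roses. There is a filling set $\A$, of total length at most $2n$ in $u$, and a sequence of folds from $u$ to $m$ in which every graph over $m$ carries $\A$.
\end{lemma}

\begin{proof}
Write a basis for $u$ as words in a basis for $m$, and conjugate so that their total length is minimal. This makes $u$ a graph over $m$. At most $n$ of the $2n$ directions at the vertex of $u$ begin with the same label, since otherwise conjugating by that label would shorten the words. So the graph of legal turns has minimal degree at least $n$, and it has a Hamiltonian cycle by Dirac's theorem. This cycle is a union of two perfect matchings. Each matching defines a collection of legal circles which crosses every petal once. Let $\A$ consist of the classes of these circles.

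Given a sphere, apply Lemma \ref{tip} to $u$ and the partition defined by one of its edges. The Hamiltonian cycle stays connected when $D^0$ is removed, so a circle of $\A$ turns from $D^+$ to $D^-$. Its class is not elliptic in the sphere. Thus $\A$ fills. Now fold until $m$ is reached.
\end{proof}

We call such a sequence a \emph{folding path} from $u$ to $m$. We say that $z^+$ \emph{precedes} $z$ if $z$ is obtained from $z^+$ by some of its folds.

\section{Return groups and distance in the splitting graph}\label{sec:return}

The goal of this section is to measure progress in $\Z$ along a folding path by a Lipschitz function which is defined in terms of legal lines. At the end we use this function to show that quasi-geodesics of $\K$ which progress in $\Z$ are Morse.

\begin{defn}
Let $z^+$ precede $z$ in a sequence of folds of recurrent graphs, and let $e$ be a letter of $T_z$. The \emph{return group} $R(e;z^+)$ is generated by the elements $g\in F$ such that $e$ and $ge$ lie in the image of a single natural edge of $T_w$, for some graph $w$ between $z^+$ and $z$ inclusive.
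\end{defn}

This generating set is finite. The group grows as $z^+$ moves back along the sequence, and it contains $R(e';z^+)$ whenever $e'$ is a letter of an intermediate graph which maps to $e$. A line through a letter contains the whole natural edge of that letter. Therefore:
\begin{equation}\label{star}
\begin{gathered}
\text{for each generator $g$ there is a letter $e^+$ of $T_{z^+}$ such that}\\
\text{every legal line through $e^+$ maps to a legal line through $e$ and $ge$.}
\end{gathered}
\end{equation}

\begin{prop}\label{key}
There is a constant $c_1$ with the following property. Let $\cdots\to z_2\to z_1\to z_0$ be a finite or infinite sequence of folds of recurrent graphs, and let $e$ be a letter of $T_{z_0}$. Suppose that no $R(e;z_i)$ is rigid. Then the index set is a union of at most $c_1$ intervals $I$, for each of which there is a vertex $U$ of $\Z$ such that every $z_i$ with $i\in I$ has a sphere compatible with $U$.
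\end{prop}

\begin{proof}
By Lemma \ref{rigid}(1), all the groups $R(e;z_i)$ fix a common vertex $v$ of some splitting $T$. If a letter of $T_{z_i}$ maps to $ge$, give it the \emph{value} $gv$. By the definition of return groups, two such letters on the same natural edge have the same value. Let $V_i$ be the free splitting obtained by collapsing all the other letters. For a vertex $a$ of $V_i$, let $\Omega(a)$ be the set of values of the edges at $a$. Call $a$ \emph{singular} if $|\Omega(a)|>1$. A singular vertex is the image of a natural vertex, so there are at most $2n$ orbits of them.

Blow up each vertex $a$ of $V_i$ to a copy of the convex hull of $\Omega(a)$ in $T$, attaching each edge at its value. Then collapse the edges which came from $V_i$, and call the resulting tree $U_i$. It maps equivariantly to $T$, so $F$ fixes no point of it. The stabilizer of an edge of $U_i$ is the intersection of the free factor $\Stab(a)$ with an edge stabilizer of $T$, so it is trivial or maximal cyclic. Hence the minimal subtree of $U_i$ is a splitting, and by construction it is compatible with $V_i$. It remains to show that $U_i$ changes at most a bounded number of times.

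If the fold $z_{i+1}\to z_i$ identifies letters without values, then $V_{i+1}=V_i$ and $U_{i+1}=U_i$. Otherwise it induces a fold $V_{i+1}\to V_i$ of two edges with the same value. Let $b,b'$ be their far endpoints. The fibers of the map on vertices are the classes of the equivalence relation generated by $gb\sim gb'$, and $\Omega(gb)\cap\Omega(gb')\neq\emptyset$. For a vertex $a$ of $V_i$, the set $\Omega(a)$ is the union of the corresponding sets over the fiber. It follows that $a$ is singular if and only if its fiber contains a singular vertex. Moreover, if the fiber contains exactly one singular vertex $b_0$, then $\Omega(a)=\Omega(b_0)$.

So the singular vertices of $V_{i+1}$ map onto those of $V_i$. If this map is injective, then the induced map $U_{i+1}\to U_i$ is bijective on edges, and is an isomorphism. If it is not injective, then either the number of orbits of singular vertices drops, or the stabilizer of one of them grows. These stabilizers form a free factor system, so the sum of their ranks is at most $n$, and it increases when a stabilizer grows. Thus there are at most $2n(n+1)$ non-injective steps.
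\end{proof}

Put $C_1=5c_1$. The proposition has the following immediate consequence.

\begin{cor}\label{farrigid}
If $z^+$ precedes $z$ on a folding path and $d_\Z(z,z^+)>C_1$, then $R(e;z^+)$ is rigid for every letter $e$ of $T_z$. \hfill$\square$
\end{cor}

We now turn rigidity into a lower bound on distance. A line with endpoints $\xi,\eta\in\partial F$ \emph{crosses} an edge $s$ of a splitting if, for every vertex $v$ and all sequences $g_i\to\xi$ and $h_i\to\eta$ in $F$, the edge $s$ separates $g_iv$ from $h_iv$ for large $i$. For free splittings this has its usual meaning. A line which crosses two edges crosses all edges between them. Whether it crosses $s$ is unaffected by collapsing other orbits of edges.

\begin{defn}
A letter $e$ of a recurrent graph \emph{forces} an edge $s$ of a splitting $S$ if every legal line through $e$ crosses $s$. In this case we also say that $e$ forces $S$.
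\end{defn}

Every sphere of $z$ is forced by a letter of $T_z$. If $z^+$ precedes $z$, then whatever is forced by a letter of $T_z$ is forced by each of its preimages in $T_{z^+}$.

\begin{prop}\label{levels}
Let $z_0=m,z_1,\dots,z_k$ be graphs on a folding path to $m$, such that $z_{j+1}$ precedes $z_j$ and $R(e;z_{j+1})$ is rigid for every letter $e$ of $T_{z_j}$. For a vertex $S$ of $\Z$, let $\tau(S)$ be the least $j$ such that a letter of $T_{z_j}$ forces $S$, or $k+1$ if there is none. Then:
\begin{enumerate}
\item $\tau$ is $1$-Lipschitz on $\Z$.
\item If $z$ equals or precedes $z_j$, then $\tau(S)\geq j-12n$ for every sphere $S$ of $z$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $S,S'$ be adjacent, with $\tau(S)=j<k$, and work in their two-edge common refinement. Let $e$ be a letter of $T_{z_j}$ forcing an edge $s$ of $S$. The edge $s$ collapses to a vertex $v$ of $S'$. By rigidity, some generator $g$ of $R(e;z_{j+1})$ does not fix $v$, so there is an edge of $S'$ between $s$ and $gs$. The letter $e^+$ from \eqref{star} forces $s$ and $gs$, hence also this edge. So $\tau(S')\leq j+1$.

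(2) Suppose that a letter $e$ of $T_{z_i}$ forces a finite nonempty set of edges of the sphere $S$. This set is not invariant under any $g\neq1$. By \eqref{star}, some letter of $T_{z_{i+1}}$ forces a strictly larger set. So if $\tau(S)\leq j$, a letter of $T_z$ forces more than $j-\tau(S)$ edges of $S$. These are natural edges of $T_z$, and Lemma \ref{recurrent}(2) applies.
\end{proof}

Every folding path has a sequence of \emph{standard levels}. Put $z_0=m$, and let $z_{j+1}$ be the first graph preceding $z_j$ with $d_\Z(z_j,z_{j+1})>C_1$, for as long as there is one. By Corollary \ref{farrigid}, Proposition \ref{levels} applies to them. We call $\tau$ the \emph{level function} of the path. Since $j-12n\leq\tau(\psi(z_j))\leq j$, the standard levels form a uniform quasi-geodesic in $\Z$. This recovers the known fact that folding paths follow geodesics, together with the estimate that we need.

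\begin{cor}\label{standard}
There is $C_2$ such that the image in $\Z$ of any folding path from $u$ to $m$ is within Hausdorff distance $C_2$ of any geodesic from $\psi(u)$ to $\psi(m)$. Moreover, $\tau(\psi(z))\geq d_\Z(z,m)/C_2-C_2$ for every $z$ on the path. \hfill$\square$
\end{cor}

\begin{lemma}\label{finite}
For every integer $r\geq0$ there is $D$ with the following property. Let $x,y$ be markings with $d_\Z(x,y)\geq D$, and let $B\geq0$. Then there are only finitely many markings $x'$ with $d_\Z(x,x')\leq r$ for which some marking $y'$ satisfies $d_\Z(y,y')\leq r$ and $d(x',y')\leq B$.
\end{lemma}

\begin{proof}
After changing the constants, we may assume that $x$ and $y$ are roses. Take a folding path from $y$ to $x$ with its standard levels. For $D$ large there are more than $r+1$ levels, and $\tau>r+1$ on every sphere of $y'$. As $\tau(\psi(x'))\leq r$, a letter $e$ of $T_{z_r}$ forces an edge $s$ of $T_{x'}$. There are finitely many choices for $e$ up to translation.

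Let $g$ be a generator of the rigid group $R(e;z_{r+1})$, and let $e^+$ be as in \eqref{star}. The legal lines through $e^+$ all cross $s$ and $gs$, but they have no common edge in $T_{y'}$. The trees $T_{x'}$ and $T_{y'}$ are equivariantly quasi-isometric, with constants depending only on $B$. So the distance from $s$ to $gs$ is bounded in terms of $B$. Now apply Lemma \ref{rigid}(2).
\end{proof}

\begin{prop}\label{converse}
If $\gamma$ is a quasi-geodesic in $\K$ and $\psi\circ\gamma$ is a quasi-geodesic in $\Z$, then $\gamma$ is Morse, with gauge depending only on the two pairs of constants.
\end{prop}

\begin{proof}
We check Lemma \ref{middle}. Let $\sigma$ be a path from $\gamma(a)$ to $\gamma(b)$ of length at most $A(b-a)$. For a marking $z$, let $p(z)\in[a,b]$ be the parameter of a closest point to $\psi(z)$ on $\psi\circ\gamma|_{[a,b]}$. By hyperbolicity there is $C$ such that $p$ changes by at most $C$ along an edge. Likewise, for $r$ large, $p$ changes by at most $C(\ell/r+1)$ along a path of length $\ell$ whose image stays $r$ away from $\psi\circ\gamma|_{[a,b]}$. Fix such an $r\geq 40AC$. Let $M$ be a large constant. We may assume that $b-a\geq12M$.

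The middle third of $[a,b]$ contains at least $(b-a)/4M$ intervals of length $M$ with disjoint interiors. Cutting $\sigma$ at the first times when $p$ passes their endpoints, we find a subpath of length at most $4AM$ along which $p$ runs across one of them, up to an error of $C$. By the choice of $r$, the image of this subpath comes within $r$ of $\psi\circ\gamma|_{[a,b]}$. Let $x'$ and $y'$ be the first and last points where it does. Then $p(x')$ and $p(y')$ are within $M/10+3C$ of the two endpoints of the interval.

Put $x=\gamma(p(x'))$ and $y=\gamma(p(y'))$. For $M$ large, $d_\Z(x,y)$ exceeds the constant of Lemma \ref{finite} for $r+2$. Since $d(x,y)$ is bounded, the pair $(x,y)$ lies in one of finitely many $\Out(F_n)$-orbits. Lemma \ref{finite} therefore bounds $d(x,x')$.
\end{proof}

\section{Projections of sphere stabilizers to Morse subsets}\label{sec:proj}

In this section we show that the subgraphs $\K_S$ have small projections to any Morse subset which is not coarsely dense. We begin with a version of the Lipschitz retraction of Handel and Mosher \cite{HM13b}.

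Let $V$ be a free splitting, possibly with vertices of valence two. For each oriented edge $e$ of $V$, choose equivariantly a point $\xi_e\in\partial F$ on the side towards which $e$ points. For a vertex $a$ let $\Xi_a=\{\xi_e: e\text{ starts at }a\}$.

\begin{lemma}\label{retract}
There is a $1$-Lipschitz retraction $\ret:\K\to\K_V$ with the following property. If an edge of $T_x$ divides $\Xi_a$ into two nonempty sets, then $\ret(x)$ collapses onto the blow-up of $V$ at $a$ along this partition. In particular, $\K_V$ is isometrically embedded, and every sphere of $x$ which is compatible with $V$ is a sphere of $\ret(x)$.
\end{lemma}

\begin{proof}
Let $H_a\subseteq T_x$ be the union of the lines joining points of $\Xi_a$. Each $\xi_e$ has a clopen neighborhood containing no other point of $\Xi_a$. So $H_a$ contains a ray to $\xi_e$ with no branch points. Cut off these rays equivariantly, and blow up each vertex $a$ of $V$ to what remains of $H_a$, attaching $e$ where its ray was cut. The result is a free, minimal action, which we call $\ret(x)$. It has the stated property by construction.

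A collapse of $T_x$ induces collapses of the trees $H_a$, so $\ret$ is $1$-Lipschitz. If $x\in\K_V$, then $H_a$ is the preimage of $a$ in $T_x$ with rays attached, so $\ret(x)=x$. Finally, a sphere compatible with $V$ is a collapse of $V$ or comes from a blow-up of $V$ at some vertex $a$. In the second case it divides $\Xi_a$ just as it divides the edges at $a$.
\end{proof}

A \emph{$k$-piece path} is a concatenation of at most $k$ paths, each lying in $\K_S$ for some sphere $S$. Every edge of $\K$ is a $1$-piece path.

\begin{lemma}\label{fewletters}
Let $z$ be a recurrent graph over a marking $x$, with $k$ letters over the edge $q$ of $x$. Then $z$ is joined to $x$ by a $k$-piece path of length at most $2^kd(z,x)$.
\end{lemma}

\begin{proof}
Let $V$ be the splitting obtained from $z$ by collapsing the letters not over $q$. We prove by induction on $k$ that the conclusion holds with $z$ replaced by any $w\in\K_V$. Fold letters not over $q$ for as long as possible. This does not change $V$, and afterwards the preimage in $T_z$ of each vertex of $V$ embeds in $T_x$. If we have reached $x$, then $V$ is the sphere of $q$, and we take a geodesic in $\K_V$.

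Otherwise there are letters $e_1,\dots,e_l$, with $l\geq2$, which start at a common vertex and map to the same lift $\tilde q$ of $q$. Take a maximal such set, and let $a$ be the corresponding vertex of $V$. Folding these letters gives a recurrent graph with fewer letters over $q$, and a corresponding splitting $V'$.

For each oriented edge $e$ of $V$, let $\xi_e$ be the endpoint of a legal ray starting with $e$. The edge $\tilde q$ separates $\xi_{e_1},\dots,\xi_{e_l}$ from the rest of $\Xi_a$. By Lemma \ref{retract}, $w'=\ret(x)$ lies in $\K_V\cap\K_{V'}$, and $d(w,w')\leq d(w,x)$. Join $w$ to $w'$ in $\K_V$, and apply the induction hypothesis to $w'$, noting that $d(w',x)\leq2d(w,x)$. This gives $k$ pieces, of total length at most $(2^k-1)d(w,x)$.
\end{proof}

Call a sphere \emph{thick} if its vertex groups have rank at least two. As $n\geq3$, every non-separating sphere is thick. If $S$ is not thick, it is of the form $A*\mathbb Z$, and $\K_S\subseteq\K_{S'}$ for a non-separating sphere $S'$.

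\begin{lemma}\label{detour}
There is $C_3$ such that, if $S$ is thick, $x,y\in\K_S$, and $d(x,c)=d(y,c)=D$, then $x$ and $y$ are joined by a path of length at most $C_3D+C_3$ which avoids the ball of radius $D/C_3-C_3$ about $c$.
\end{lemma}

\begin{proof}
We can twist the edge of $S$ at either end by an element of the adjacent vertex group, and twists at opposite ends commute. For $S=A*\langle b\rangle$ non-separating, these are the maps $b\mapsto\alpha b$ and $b\mapsto b\beta$ which fix $A$. For $S=A*A'$ separating, they are the inner automorphisms of the two factors. There are finitely many orbits of markings. So we can choose nontrivial twists $f_1,f_2$ at the two ends such that each of the pairs $(x,f_1)$ and $(y,f_2)$ comes from a fixed finite list of orbits. In particular $d(x,f_1x)$ and $d(y,f_2y)$ are uniformly bounded.

Let $f_1$ be the twist by $\alpha\in A$. Send a marking in $\K_S$ to the minimal subtree of $A$, based at its point closest to the twisted edge. This is a $1$-Lipschitz map to the spine of based marked graphs for $A$, on which $\Aut(A)$ acts properly and cocompactly. Under this map $f_2$ acts trivially, and $f_1$ acts as an inner automorphism of infinite order. Cyclic subgroups of $\Aut(A)$ are undistorted \cite{Ali02}, and $\K_S$ is isometrically embedded. Hence, for a uniform $C$ and all $i,j$,
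\[d(x,f_1^if_2^jx)\geq|i|/C-C,\qquad\text{and similarly}\qquad d(y,f_1^if_2^jy)\geq|j|/C-C.\]

In particular $i\mapsto f_1^ix$ is a uniform quasi-geodesic. For $C_3$ large, its two halves cannot both meet the given ball. Replacing $f_1$ by its inverse if necessary, we may assume that the positive half avoids it. We do the same for $f_2$ and $y$. Now let $a$ be a large multiple of $D+1$, and follow the route
\[x,\quad f_1^ax,\quad f_1^ay,\quad f_1^af_2^ay,\quad f_1^af_2^ax,\quad f_2^ax,\quad f_2^ay,\quad y.\]
The second, fourth and sixth legs are translates of a geodesic $[x,y]$. The others follow orbits of $f_1$ or $f_2$ in bounded steps. The first and last legs avoid the ball. Every other point is within $2D$ plus a constant of some $f_1^af_2^jx$ or $f_1^if_2^ay$, so it is far from $c$ by the displayed inequalities.
\end{proof}

\begin{prop}\label{dichotomy}
For every $N$ there is $D_0$ such that each $N$-Morse subset $Y\subseteq\K$ is either $D_0$-dense or has the following property: for every $r$, the diameters of the sets $\K_S\cap\Nhbd_r(Y)$ are bounded in terms of $N$ and $r$.
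\end{prop}

\begin{proof}
It suffices to consider thick spheres. Let $r_1$ be given by Lemma \ref{contract} for $\epsilon=1/(10C_3^2)$, and put $Y_S=\K_S\cap\Nhbd_{r_1}(Y)$. Geodesics with endpoints in $Y_S$ lie in $\Nhbd_{r_2}(Y)$ for some $r_2\geq r_1$ depending only on $N$.

We claim that there is $D$ such that $\diam Y_S\geq2D$ implies $\K_S\subseteq\Nhbd_D(Y_S)$. If not, choose $x\in\K_S$ at distance exactly $D$ from $Y_S$, and a closest point $c\in Y_S$. On a geodesic in $\K_S$ from $c$ to a distant point of $Y_S$, take the point $y$ at distance $D$ from $c$. Let $c'$ be the first point of $\Nhbd_{r_2}(Y)$ on the path from $x$ to $y$ given by Lemma \ref{detour}. Apply Lemma \ref{contract} to this path up to $c'$, and to a geodesic in $\K_S$ from $x$ to $c$. Both $c$ and $c'$ are within $\epsilon C_3D$ plus a constant of $\pi(x)$. For large $D$ this contradicts $d(c,c')\geq D/C_3-C_3$, and the claim follows.

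Next, if the diameter of $\K_S\cap\Nhbd_r(Y)$ is large enough in terms of $r$, then $\diam Y_S\geq2D$. To see this, join two distant points of this set by a geodesic in $\K_S$. Apply Lemma \ref{contract} before its first point in $Y_S$ and after its last one, or to the whole geodesic if it misses $Y_S$.

So the second alternative holds unless some $Y_S$ has diameter at least $2D$. In that case $\K_S\subseteq\Nhbd_{D+r_1}(Y)$. By the last two paragraphs, the same then holds for every thick $S'$ such that $\K_S\cap\K_{S'}$ is unbounded. Every thick sphere is related in this way to a sphere of some rose. Any two spheres of a rose are related, as we can twist along a third petal. Roses which differ by a Nielsen move have a common sphere. Hence all roses lie in $\Nhbd_{D+r_1}(Y)$.
\end{proof}

For the rest of this section and throughout the next, $Y\subseteq\K$ is an $N$-Morse subset which is not $D_0$-dense. Constants may depend on $N$, but not otherwise on $Y$.

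\begin{lemma}\label{proj}
For every $\epsilon>0$ there are $r,B$ such that the following holds. If $\sigma$ is a concatenation of $k$ paths, each lying in some $\K_S$ or outside $\Nhbd_r(Y)$, then
\[d(\pi(\sigma_-),\pi(\sigma_+))\leq\epsilon\big(|\sigma|+d(\sigma_-,Y)\big)+kB.\]
\end{lemma}

\begin{proof}
Take $r$ from Lemma \ref{contract}. From each of the $k$ paths which meets $\Nhbd_r(Y)$, remove the part between its first and last points in $\Nhbd_r(Y)$. By Proposition \ref{dichotomy}, each removed part moves $\pi$ by a bounded amount. Apply Lemma \ref{contract}, in the appropriate direction, to the remaining arcs. There are at most $k+1$ of them, and each has an endpoint in $\Nhbd_r(Y)$ unless nothing was removed.
\end{proof}

\begin{lemma}\label{fixed}
Let $U$ be a vertex of $\Z$, let $z$ be a marking with a sphere compatible with $U$, and let $\epsilon,r_0>0$. There is $B'$ such that, whenever $d(z,Y)\leq r_0$ and $z'$ has a sphere compatible with $U$,
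\[d(\pi(z),\pi(z'))\leq\epsilon\, d(z,z')+B'.\]
\end{lemma}

\begin{proof}
Let $S,S'$ be these spheres of $z,z'$, and put $\ell=d(z,z')$. It suffices to find a path from $z$ to $z'$, of length at most $11\ell$ plus a constant, to which Lemma \ref{proj} applies with bounded $k$.

Suppose that $U$ is free, and fix $u\in\K_U$. The retraction to $\K_{S'}$ sends $u$ to a marking $w\in\K_U\cap\K_{S'}$ with $d(w,z')\leq d(u,z')$. Go from $z$ to $u$, then to $w$ in $\K_U$, and then to $z'$ in $\K_{S'}$.

Otherwise, let $\theta$ be the Dehn twist along the edge of $U$. It has infinite order, because the edge group is maximal cyclic and the vertex groups are non-abelian \cite{CL95}. It fixes every splitting compatible with $U$. Given a constant $c$, choose $a$ with $4\ell+c\leq d(z,\theta^az)\leq4\ell+c+d(z,\theta z)$. Join $z$ to $\theta^az$ by a geodesic in $\K_S$. By Lemma \ref{proj} this geodesic has small projection, so for suitable $c$ we have $d(\theta^az,Y)>\ell+r$. Then $\theta^a[z,z']$ lies outside $\Nhbd_r(Y)$. Follow it to $\theta^az'$, and return to $z'$ in $\K_{S'}$.
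\end{proof}

\section{Morse geodesics make progress in the splitting graph}\label{sec:progress}

We now prove Theorem \ref{detect}(1). Let $\gamma:[0,L]\to\K$ be a geodesic with endpoints in $Y$. We show that $\psi\circ\gamma$ is uniformly proper and that it does not backtrack. Both steps rest on knowing where the graphs of a folding path project to $Y$, and we find this out by moving them along a sequence of roses.

\begin{lemma}[Transport]\label{transport}
There is $C_4$ with the following property. Let $z$ be a graph over a rose $x$ which carries and is covered by $\A$, and let $x'$ differ from $x$ by an elementary Nielsen move. Then there is a graph $z'$ over $x'$ which carries $\A$, with $d(z,z')\leq C_4$. If a natural edge of $z$ has $\ell\geq8$ letters, then $z'$ has a natural edge with the same sphere and at least $\ell/4$ letters.
\end{lemma}

\begin{proof}
Let the move replace the basis element $a$ by $a'=ab^{-1}$. Subdivide each letter of $z$ labelled $a$ into two letters labelled $a'b$. In a cyclically reduced word, this substitution creates one cancelling pair for each occurrence of $ab^{-1}$ or its inverse. Once these pairs are removed, the word is cyclically reduced again. So for each turn $ab^{-1}$ of $z$ which is crossed by a circle of $\A$, fold the two letters labelled $b$ which now form this turn. Then delete hanging trees. The resulting graph $z'$ carries $\A$.

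A letter labelled $b$ is involved in folds only at its terminal vertex. The folds at vertices of valence two do not change the marking, and they leave each natural edge with at least $\ell/2$ of its $\ell$ letters. There are boundedly many folds at natural vertices, and they involve only the first and last letters of natural edges. Both assertions follow.
\end{proof}

Define $h(z)=d(\gamma(0),\pi(z))$. Since $\gamma$ stays near $Y$, the difference $h(\gamma(s))-s$ is bounded. Fix an integer $t\in[0,L]$ and a rose $m$ with $d(m,\gamma(t))\leq1$.

\begin{defn}
Let $0<\kappa\leq1$. A marking $z$ is \emph{$\kappa$-ahead} if there is a path $\sigma$ from $m$ to $z$ with
\[h(\sigma(i))-t\geq\kappa i-1/\kappa\quad\text{for all }i.\]
It is \emph{$\kappa$-behind} if the same holds with $t-h(\sigma(i))$ on the left.
\end{defn}

There is $\kappa_0$ such that the markings within distance $1$ of $\gamma(s)$ are $\kappa_0$-ahead for $s\geq t$, and $\kappa_0$-behind for $s\leq t$. If $z$ is $\kappa$-ahead, then $h(z)-t\geq\kappa\, d(z,m)-1/\kappa$. So a marking which is both $\kappa$-ahead and $\kappa$-behind is within $1/\kappa^2$ of $m$.

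\begin{prop}\label{ahead}
For every $\kappa$ there is $\kappa'$ with the following property. Let $u$ be a rose which is $\kappa$-ahead, and let $z$ be a graph over $m$ carrying a set $\A$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\A$ fills and has total length at most $2n$ in $u$.
\item[(b)] $d(z,m)\leq d(u,m)$, the set $\A$ fills, and its elements have translation length at most $6$ in some sphere $q$ compatible with $u$.
\item[(c)] $d(z,m)\leq d(u,m)$, and $\A$ consists of the classes of length at most $2$ in $u$ which avoid a given petal $q$.
\end{enumerate}
Then $z$ and all markings adjacent to it are $\kappa'$-ahead. The same statement holds with ``behind'' in place of ``ahead''.
\end{prop}

\begin{proof}
Let $\sigma:[0,\ell]\to\K$ show that $u$ is $\kappa$-ahead. Choose roses $m=x_0,x_1,\dots,x_k=u$, consecutive ones differing by a Nielsen move, which follow $\sigma$ using boundedly many moves per edge. Thus $x_j$ is boundedly close to a point $\sigma(i_j)$ with $j\leq C(i_j+1)$. Let $M$ be a large integer. Below, $C$ denotes constants independent of $M$, and $C_M$ denotes constants which may depend on it.

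Starting with $z^0=z$, use Lemma \ref{transport} to obtain graphs $z^j$ over $x_j$. Stop at the first $j$ for which $z^j$ is not covered by $\A$, or $z^j$ has at most $3n\cdot4^{M+1}$ letters, or $j=k$. Each earlier graph has a natural edge with at least $4^{M+1}$ letters, and the sphere of this edge survives the next $M$ steps. So $z$ is joined to $z^j$ by a $(j/M+1)$-piece path of length at most $C_4j$.

We claim that for some $i\in[0,\ell]$ there is a $(Ci/M+C_M)$-piece path $\eta$ from $\sigma(i)$ to $z$ of length at most $Ci+C_M$.

Suppose first that $z^j$ is covered by $\A$ and has at most $3n\cdot4^{M+1}$ letters. By Lemma \ref{recurrent}(1) it is within $C_M$ of $x_j$, and we take $i=i_j$. In case (a) this always happens, because all the graphs are covered by $\A$, and $z^k$ would have at most $2n$ letters.

In the remaining cases we take $i=\ell$. We have $d(z,m)\leq\ell$, so $d(z^j,u)\leq C\ell+C$. In case (c), a graph over $u$ which carries $\A$ is not covered by it, so $z^j$ has an uncovered letter. By Serre's lemma, the free factor generated by the petals other than $q$ is elliptic in the sphere of this letter. That factor has rank $n-1$, so $q$ is a sphere of $z^j$. We join $z^j$ to $u$ in $\K_q$.

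In case (b) we have $j=k$. If $q$ is not a sphere of $u$, blow up the vertex of $u$ along $q$, and blow up each vertex of $z^k$ at which directions from both sides of $q$ occur. This moves the two markings by at most $1$. In either case we obtain a graph which carries $\A$, over a marking having $q$ as an edge. Each natural edge of this graph lies on a circle of $\A$, so there are at most $18n$ letters over $q$. Lemma \ref{fewletters} now completes the path and proves the claim.

Adding one edge to $\eta$ if desired, we may let it end at any marking adjacent to $z$. Apply Lemma \ref{proj} to the initial segments of $\eta$, noting that $d(\sigma(i),Y)\leq i+C$. Along $\eta$, the function $h$ differs from $h(\sigma(i))$ by at most $\epsilon Ci+BCi/M$ plus a constant. Choose $\epsilon$ and then $M$ so that this is at most $\kappa i/2$ plus a constant. Then $h-t$ is at least $\kappa i/2$ minus a constant along $\eta$. The concatenation of $\sigma|_{[0,i]}$ and $\eta$ is the required path.
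\end{proof}

In particular, by (a), all graphs on a folding path to $m$ from a rose near the future of $\gamma$ are uniformly ahead. The same holds for the past and ``behind''.

\begin{prop}\label{proper}
For every $D$ there is $T$ such that $d_\Z(\gamma(t),\gamma(t'))\geq D$ whenever $t'-t\geq T$.
\end{prop}

\begin{proof}
Suppose not. Then there are sets $Y_k$, geodesics $\gamma_k$, and roses $m_k,u_k$ near $\gamma_k(t_k),\gamma_k(t'_k)$, such that $t_k'-t_k\to\infty$ while $d_\Z(m_k,u_k)$ is bounded. After translating, $m_k=m$. Take folding paths from $u_k$ to $m$. There are finitely many graphs over $m$ with a given number of letters. So a diagonal argument gives an infinite sequence of folds $\cdots\to z_1\to z_0=m$, each finite part of which is the end of one of these paths. By Lemma \ref{recurrent}(1), $d(z_i,m)\to\infty$. By Corollary \ref{standard}, $d_\Z(z_i,m)$ is bounded.

There must be an index $i_0$ and a letter $e$ of $T_{z_{i_0}}$ such that no $R(e;z_i)$ is rigid. Otherwise we could choose arbitrarily long subsequences satisfying the hypothesis of Proposition \ref{levels}, and $d_\Z(z_i,m)$ would be unbounded. By Proposition \ref{key}, there is a vertex $U$ of $\Z$ such that $z_i$ has a sphere compatible with $U$ for all large $i$.

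Let $h_k$ be the function $h$ associated with $Y_k$ and $\gamma_k$. Lemma \ref{fixed} shows that, for every $\epsilon>0$, there is a constant $B''$ with
\[h_k(z_i)-t_k\leq\epsilon\, d(z_i,m)+B''\]
for all $i$ and $k$. But each $z_i$ lies on the $k$-th folding path for some $k$. For that $k$, Proposition \ref{ahead}(a) gives $h_k(z_i)-t_k\geq\kappa'd(z_i,m)-1/\kappa'$. For $\epsilon<\kappa'$ and large $i$, this is a contradiction.
\end{proof}

The next proposition rules out backtracking. Its proof unfolds $m$ towards the past for as long as the graph continues to carry certain circles from the future. Proposition \ref{ahead} prevents this from going on for long.

\begin{prop}\label{noback}
For every $\kappa$ there is $C_5$ with the following property. Let $u^+$ be a $\kappa$-ahead rose, and let $\tau$ be the level function of a folding path from $u^+$ to $m$. If $u^-$ is a $\kappa$-behind rose, then $\tau(p)\leq C_5$ for every sphere $p$ of $u^-$.
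\end{prop}

\begin{proof}
We first fix constants. By Proposition \ref{ahead}(a) there is $\kappa_1\leq\kappa$ such that the graphs on the folding path, and their neighbors, are $\kappa_1$-ahead. Let $\kappa_2$ be the constant given by Proposition \ref{ahead} for $\kappa_1$, and put $\lambda=1/\kappa_2^2+3$. We may assume that $d(u^-,m)\geq\lambda$, since $\tau$ is Lipschitz.

By Lemma \ref{recurrent}(1), there are only boundedly many recurrent graphs $z$ over $m$ with $d(z,m)\leq\lambda$. As the maps $T_z\to T_m$ are quasi-isometries, there is $\ell_0$ with the following property. For every such $z$ and every turn on a legal line in $T_z$, the image of the line has a subpath $I$ of length at most $\ell_0$ such that every line of $T_m$ containing $I$ passes through this turn in $T_z$.

Going back along the folding path from $m$, let $w$ be the first graph such that $d(w,m)\geq\lambda+1$ and $w$ has a natural edge $E$ with at least $\ell_0$ letters. The graph following $w$ fails one of these conditions, so $w$ has boundedly many letters. Let $z_j$ be the first standard level which equals or precedes $w$. Then $j$ is bounded. If any of $w,z_j,z_{j+1},z_{j+2}$ does not exist, the number of levels is bounded, and so is $\tau$. We assume that they all exist, and show that $\tau(p)\leq j+2$.

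\smallskip
\emph{Step 1: circles from the future.} For $i\in\{j+1,j+2\}$, an \emph{$i$-return} is a path in $T_w$ with the following two properties. It begins and ends with lifts of $E$ and contains no other lift. For some letter of $T_{z_i}$, it lies in the image of every legal line through that letter. By Lemma \ref{recurrent}(2) there are finitely many $i$-returns up to translation. Regard them as loops in $w$ based at the midpoint of $E$. By \eqref{star}, they generate a group containing $R(e;z_i)$ for a letter $e$ over $E$. This group is therefore rigid.

Orient $E$. A return either crosses $E$ twice in the same direction, or is \emph{reversing}, of type $(+,-)$ or $(-,+)$. The type of a reversing return does not change when it is read backwards. Suppose that there is a reversing $(j+1)$-return. By \eqref{star}, there is a letter of $T_{z_{j+2}}$ all of whose legal lines contain the same two distinct translates of it. Between these translates there is a return of the other type. So we can choose $i$ such that either no $i$-return is reversing, or both types occur.

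Let $\A_0$ consist of the loops $a$, $bd$ and $ba^{-1}d$, where $a$, $b$, $d$ range over the $i$-returns of types $(+,+)$, $(+,-)$, $(-,+)$ respectively. They generate the subgroup represented by words with an even number of reversing returns. This subgroup has index at most two, so it is still rigid. Each loop in $\A_0$ is legal, and it leaves and returns in the positive direction of $E$. Let $\A$ be the set of conjugacy classes of the elements of $\A_0$ and of their pairwise products. By Serre's lemma, $\A$ fills. Its circles in $w$ are legal and cross $E$ at most $6$ times. Since $E$ has at least $\ell_0$ letters, every subpath of these circles with at most $\ell_0$ letters lies in an $i$-return.

\smallskip
\emph{Step 2: unfolding towards the past.} Let $\B$ be the set of classes of length at most $2$ in $u^-$ which avoid the petal $p$. Fix an edge $\tilde p$ of the sphere $p$, with its partition $\partial F=P^+\sqcup P^-$. Let $z$ be a graph over $m$ which carries $\A\cup\B$, beginning with $z=m$. Take $v$, $D^\pm$ and $D^0$ from Lemma \ref{tip}. Every line which turns from $D^+$ to $D^-$ at $v$ crosses $\tilde p$. So no circle of $\B$ makes such a turn.

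Suppose that no circle of $\A$ does either. Since $\A$ fills, one of its axes crosses $\tilde p$, so $D^0$ is nonempty. Split the image of $v$ in $z$ into two vertices, one with the directions $D^+$ and the other with the directions $D^-$, and double the letter in $D^0$. All circles of $\A\cup\B$ lift. So we obtain a graph with one more letter, which carries $\A\cup\B$ and folds onto $z$. Repeat this for as long as possible.

Collapse $w$ to a rose $u$. Then $u$ is $\kappa_1$-ahead, it is compatible with the sphere of $E$, and $d(u,m)\geq\lambda$. Suppose that a graph $z$ in the process has $d(z,m)\leq\lambda$. By Proposition \ref{ahead}(b), applied to $u$ and $\A$, it is $\kappa_2$-ahead. By Proposition \ref{ahead}(c), applied to $u^-$ and $\B$, it is $\kappa_2$-behind. Hence $d(z,m)\leq\lambda-3$, and the next graph is again within $\lambda$ of $m$. All these graphs are recurrent, so the process stops by Lemma \ref{recurrent}(1).

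We have found a recurrent graph $z$, with $d(z,m)\leq\lambda$, in which an axis of $\A$ turns from $D^+$ to $D^-$. By the choice of $\ell_0$, the image of this axis in $T_m$ has a subpath $I$ of length at most $\ell_0$ such that every line containing $I$ crosses $\tilde p$. By Step 1, $I$ lies in the image of an $i$-return. So a letter of $T_{z_i}$ forces $p$, and $\tau(p)\leq j+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{detect}(1)]
Let $Y$ be $N$-Morse and not $D_0$-dense, and let $\gamma:[0,L]\to\K$ be a geodesic between two of its points. Given integers $s\leq t\leq t'$, take roses $u^-,m,u^+$ within distance $1$ of $\gamma(s),\gamma(t),\gamma(t')$. Take folding paths from $u^-$ and $u^+$ to $m$, and let $\tau$ be the level function of the second.

Every graph $z^-$ on the first path collapses to a rose which is uniformly behind, by Proposition \ref{ahead}(a). So $\tau(\psi(z^-))$ is uniformly bounded, by Proposition \ref{noback}. Let $P$ be the Gromov product of $\psi(u^-)$ and $\psi(u^+)$ at $\psi(m)$. By hyperbolicity and Corollary \ref{standard}, there are graphs $z^\pm$ on the two paths such that $d_\Z(z^-,z^+)$ is bounded and $d_\Z(z^+,m)$ is at least $P$ minus a constant. As $\tau$ is Lipschitz, $\tau(\psi(z^+))$ is bounded. Corollary \ref{standard} now bounds $P$. Thus there is $P_0$ with
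\[d_\Z(\gamma(s),\gamma(t'))\geq d_\Z(\gamma(s),\gamma(t))+d_\Z(\gamma(t),\gamma(t'))-P_0\qquad\text{for all }s\leq t\leq t'.\]
Take an integer $T$ from Proposition \ref{proper} for $D=P_0+1$. Then $d_\Z(\gamma(0),\gamma(t+T))\geq d_\Z(\gamma(0),\gamma(t))+1$ whenever $t+T\leq L$. Hence $d_\Z(\gamma(0),\gamma(L))\geq L/T-T-1$.
\end{proof}

\section{Applications to subgroups and the Morse boundary}

We finish by deducing the remaining statements of the introduction.

\begin{proof}[Proof of Theorem \ref{detect}(2)]
One direction is Proposition \ref{converse}. For the other, the image of a quasi-geodesic is never coarsely dense, since $\Out(F_n)$ has exponential growth. So part (1) applies to the image of a Morse quasi-geodesic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A stable subgroup is strongly quasiconvex and hyperbolic \cite{Tra19}. As $\Out(F_n)$ contains $\mathbb Z^2$, it has infinite index. This proves $(1)\Rightarrow(2)$. If (2) holds, then $H$ is an undistorted Morse subset which is not coarsely dense, so Theorem \ref{detect}(1) gives (3). If (3) holds, then $H$ is undistorted, and its geodesics are uniform quasi-geodesics in both $\Out(F_n)$ and $\Z$. By Theorem \ref{detect}(2) they are uniformly Morse, which is (1). Finally, $(1)\Leftrightarrow(4)$ is \cite[Theorem 1.2]{Gar}.
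\end{proof}

\begin{proof}[Proof of Theorem \ref{mltg}]
The first statement is the implication from Morse detectable to Morse local-to-global in \cite{RST22}, and we recall the argument. Let $\gamma$ be an $N$-Morse $(\lambda,c)$-quasi-geodesic on every interval of length $L$. By Theorem \ref{detect}(2), $\psi\circ\gamma$ is a quasi-geodesic on these intervals, with constants independent of $L$. For $L$ large, hyperbolicity makes it a global quasi-geodesic. As $\psi$ is Lipschitz, $\gamma$ is a quasi-geodesic too, and it is uniformly Morse by Theorem \ref{detect}(2).

For each integer $k\geq1$, the geodesic rays from the identity whose images in $\Z$ are $(k,k)$-quasi-geodesics have a common Morse gauge $N_k$. Every Morse ray is of this kind for some $k$. So the Morse boundary is the union of the compact strata defined by the gauges $N_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{elements}]
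By Theorem \ref{detect}(2), an element is Morse if and only if it acts loxodromically on $\Z$. By \cite[Theorem 1.1]{GW}, this is equivalent to the stated condition on laminations.

Let $\phi$ be induced by a pseudo-Anosov homeomorphism of a sphere with $n+1$ holes. Its attracting lamination lifts to a minimal, filling lamination in every finite cover. By Scott's theorem \cite{Sco78}, a finitely generated subgroup of infinite index is carried by a proper subsurface of a finite cover, so it does not carry this lamination. In particular no vertex group of a one-edge splitting does. Thus $\phi$ is Morse, and $\langle\phi\rangle$ satisfies Theorem \ref{main}(4). However, a power of $\phi$ fixes the primitive conjugacy class of a boundary curve. So $\langle\phi\rangle$ has bounded orbits in the free factor graph and is not convex cocompact.
\end{proof}

\end{document}
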